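\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}{Corollary}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]

\title[Newton's equations with H\"older forces]{Almost everywhere uniqueness of trajectories for Newton's equations with H\"older continuous forces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Newton's equation in $\R^d$, with a bounded force of class $C^\alpha$ in space, has exactly one solution for almost every initial position and velocity, provided that $\alpha>\max\{3/5,d/(d+1)\}$. Uniqueness holds among all solutions, and not only among those that form a measure preserving flow. For pair interactions the exponent does not depend on the number of particles: $\alpha>2/3$ suffices for the $N$-body problem in $\R^3$. The proof rests on an averaging estimate for families of trajectories that may concentrate at small scales.
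\end{abstract}

\maketitle

{\it MS Classifications:} 34A12, 35Q83, 70F10, 35Q49.

\section{Introduction}

Classical mechanics is expected to be deterministic: positions and velocities at one instant should fix the whole motion. The Cauchy--Lipschitz theorem confirms this for Lipschitz forces. For a force that is only H\"older continuous, the conclusion fails, as is seen from a particle at rest at the origin and subject to $\ddot X=|X|^\alpha$. In that example the bad initial datum is exceptional. One may thus ask whether determinism survives for \emph{almost every} initial datum, even if the force is rough at every point.

\medbreak
We study this question for the system
\begin{equation}\label{newton}
\ddot X(t)=E(t,X(t)),\qquad (X(0),\dot X(0))=z\in\R^m\times\R^m,
\end{equation}
on the time interval $[0,1]$. Any bounded interval can be reached by rescaling. The force is a finite sum
\begin{equation}\label{force}
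E(t,x)=\sum_i E_i(t,P_ix),\qquad \sup_{t\in[0,1]}\|E_i(t,\cdot)\|_{C^\alpha(\R^d)}<\infty,
\end{equation}
where the maps $P_i:\R^m\to\R^d$ are linear and onto, and the $E_i:[0,1]\times\R^d\to\R^m$ are bounded and Borel. For $m=d$, this is an arbitrary H\"older force on $\R^d$. For $m=Nd$, it covers the $N$-body problem
\begin{equation}\label{nbody}
\ddot X_j=\sum_{k\ne j}K_{jk}(X_j-X_k),\qquad X_1,\dots,X_N\in\R^d.
\end{equation}
The statistical counterpart of \eqref{newton} is the Liouville, or linear Vlasov, equation
\begin{equation}\label{vlasov}
\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v(Ef)=0.
\end{equation}

\medbreak
Two notions of uniqueness have to be distinguished. The first one, due to DiPerna and Lions \cite{DL}, is uniqueness of the \emph{flow}: one only admits families of trajectories that do not concentrate the Lebesgue measure. It holds for Sobolev forces \cite{DL} and for $BV$ forces \cite{Bou,Amb}. Champagnat and Jabin \cite{CJ} discovered that the second order structure allows for less than one derivative, and treated time independent forces in $H^{3/4}\cap L^\infty$.

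The second notion is uniqueness of the \emph{trajectory} for almost every initial datum. It is stronger, since the competing solutions may now gather on a null set. For divergence free first order equations, it holds if the field is in $W^{1,p}$ with $p$ larger than the dimension \cite{CC}, and may fail if $p$ is smaller \cite{BCD,Kum}. In Kumar's example \cite{Kum}, it fails on a set of full measure for a field whose H\"older exponent is arbitrarily close to $1$. Uniqueness of trajectories for rough fields is also known when randomness is put into the equation, either through a noise \cite{Dav,CG} or through the field itself \cite{CHR}. For \eqref{newton}, we are not aware of any result of this type for general forces in a class $C^\alpha$ with $\alpha<1$, apart from the integrable case of one autonomous degree of freedom.

\medbreak
We show that no randomness is needed besides that of the initial datum. To obtain a quantitative statement, we set
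$$\|X\|:=\max_{t\in[0,1]}\bigl(|X(t)|+|\dot X(t)|\bigr)$$
and, for $z=(x,v)$ and $\eps\ge0$, we denote by $\cT_\eps(z)$ the set of all curves $Y\in C^{1,1}([0,1];\R^m)$ such that
$$|Y(0)-x|+|\dot Y(0)-v|\le\eps\quad\hbox{and}\quad|\ddot Y-E(t,Y)|\le\eps\ \hbox{ a.e.}$$
Diameters refer to the norm $\|\cdot\|$, and $B_R$ is the closed ball of radius $R$ in $\R^{2m}$.

\begin{theo}\label{main}
Let $E$ satisfy \eqref{force}. Set $n=d-1$ if $d\ge2$ and the $E_i$ do not depend on time, and $n=d$ otherwise. Assume that
\begin{equation}\label{range}
\max\Bigl\{\frac35,\frac n{n+1}\Bigr\}<\alpha<1.
\end{equation}
Then \eqref{newton} has exactly one solution for almost every $z\in\R^{2m}$.

Moreover, for every $R>0$ there is a constant $C$ such that, for all $\eps\in(0,1]$ and $\Lambda\ge2$,
\begin{equation}\label{stab}
\bigl|\{z\in B_R:\ \diam\cT_\eps(z)\ge\Lambda\eps\}\bigr|\le C(\log\Lambda)^{\frac12-\alpha}.
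\end{equation}
\end{theo}

In particular, the $N$-body problem \eqref{nbody} in $\R^3$ is deterministic for almost every initial state as soon as the kernels are in $C^\alpha$ with $\alpha>2/3$, whatever the value of $N$. In the plane, $\alpha>3/5$ is enough.

Inequality \eqref{stab} says that, outside a small set of data, every perturbation of size $\eps$ has an effect of size $O(\eps)$, as it would for a Lipschitz force. The perturbation may be chosen in the worst possible way for each datum. For instance, if $E$ is autonomous, freezing the force on time steps of length $h$ produces an element of $\cT_{Ch^\alpha}(z)$. This explicit scheme, which need not preserve the volume, therefore converges in measure at the rate $h^\alpha$.

\medbreak
The theorem also gives uniqueness for \eqref{vlasov} in the class of measures.

\begin{coro}\label{cor}
Under the assumptions of Theorem \ref{main}, let $f_0\in L^1(\R^{2m})$ be a probability density. Then \eqref{vlasov} has a unique narrowly continuous solution with values in probability measures and initial value $f_0$. It is the image of $f_0$ under the flow of \eqref{newton}.
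\end{coro}

The existence of non-Lagrangian solutions to \eqref{vlasov} below the threshold $3/4$ of \cite{CJ} is listed as an open question in \cite{Li}. For $n\le2$, the corollary excludes nonnegative ones in a range of H\"older classes below that threshold.

\medbreak
We do not claim that \eqref{range} is optimal, and we do not determine the best H\"older exponent. On the other hand, Theorem \ref{main} does not follow from the uniqueness of the flow. The next statement shows that the two notions differ for Newton's equation too, even for continuous potential forces to which \cite{DL} applies.

\begin{prop}\label{counter}
Let $m=d\ge2$ and $R,\eta>0$. There is a continuous, compactly supported force $E=-\nabla_xV$ on $[0,1]\times\R^d$, smooth for $t>0$, with
$$\sup_{t\in[0,1]}\bigl(\|E(t)\|_{L^\infty}+\|\nabla E(t)\|_{L^d}\bigr)\le\eta,$$
such that \eqref{newton} has uncountably many solutions for every $z\in B_R$.
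\end{prop}

Let us indicate where the ingredients of the proof come from. As in \cite{CC,BCD}, we compare an arbitrary trajectory with one taken from an incompressible family. As in \cite{CJ,Dav}, we integrate the force in time before estimating it, so as to use its oscillations. The cancellation is measured by a velocity averaging estimate in the spirit of \cite{GLPS}, which we prove by the commutator method of Jabin, Lin and Tadmor \cite{JLT} (see also \cite{AL}).

The new difficulty is that averaging estimates need a spread-out family of curves, while nothing is assumed about the competitors. We use the fact that, as long as they stay within a distance $\delta$ of an incompressible family, they are spread out down to the scale $\delta$. For wavelengths slightly below $\delta$, the gain due to averaging outweighs the possible concentration. For much smaller wavelengths, the H\"older bound alone is enough. The condition $\alpha>n/(n+1)$ makes these two ranges overlap.

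\medbreak
Section \ref{prel} collects the notation and a few standard facts. In Section \ref{res}, we restate the theorem for pairs of trajectories and outline its proof, which occupies Section \ref{proof}. Corollary \ref{cor} and Proposition \ref{counter} are proved in the appendix.

\section{Preliminaries}\label{prel}

We write $|A|$ for the Lebesgue measure of $A$, and $\widehat g$ for the unitary Fourier transform of $g$. For a function $\psi$ on $\R^k$, we put $\psi_\ell:=\ell^{-k}\psi(\cdot/\ell)$. Constants denoted by $C$ may depend on the force and on the fixed bounds in the statements. They never depend on the scales $\eps,\delta,\ell,\varrho,\theta,\kappa$, nor on the time interval $J$.

\subsection*{Dyadic decomposition}
Let $\cS_0$ be the set of complex valued functions $\psi$ on $\R^d$ with $\widehat\psi\in C_c^\infty(\R^d\setminus\{0\})$. Fix a Schwartz function $\chi$ of integral $1$, whose Fourier transform is compactly supported and constant near the origin. Then $\varphi:=\chi-\chi_2$ belongs to $\cS_0$. Sums over $\ell$ always run over the numbers $2^{-k}$, $k\ge0$.

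\begin{lem}\label{basic}
Let $G\in C^\alpha(\R^d)$ have compact support, with $0<\alpha<1$.
\begin{enumerate}[label=(\alph*)]
\item For $\psi\in\cS_0$, we have $\|\psi_\ell*G\|_{L^\infty}\le C\ell^\alpha$.
\item We have $G=\chi_2*G+\sum_\ell\varphi_\ell*G$ with uniform convergence, and $\chi_2*G$ is Lipschitz.
\item For all $\ell>0$, we have $\|\one_{\{|\xi|\ge1/\ell\}}\widehat G\|_{L^2}\le C\ell^\alpha$.
\end{enumerate}
The bounds depend on $G$ only through its $C^\alpha$ norm and the size of its support.
\end{lem}

\begin{proof}
Item (a) holds because $\psi$ has mean zero, and the sum in (b) is telescopic. For (c), average the inequality
$$\int|e^{ih\cdot\xi}-1|^2|\widehat G(\xi)|^2\dd\xi=\|G(\cdot+h)-G\|_{L^2}^2\le C|h|^{2\alpha}$$
over $|h|\le\ell$.
\end{proof}

\subsection*{Families of trajectories}
A \emph{family of curves} is a measurable map from a finite measure space to $C^1(J;\R^m)$, where $J$ is a compact interval. We usually omit the parameter $\omega$ of the family. By the Arzel\`a--Ascoli theorem and the continuity of $E$ in $x$, the set of pairs $(z,Y)$ with $z\in B_R$ and $Y\in\cT_\eps(z)$ is compact in $\R^{2m}\times C^1$.

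\begin{lem}\label{incomp}
For every $R>0$, there is a probability measure $\mu$ on the set of solutions to \eqref{newton} with $z\in B_R$, under which the initial datum is uniformly distributed on $B_R$ and
$$\mu\{(X(t),\dot X(t))\in A\}\le|A|/|B_R|$$
for all $t\in[0,1]$ and all Borel sets $A\subset\R^{2m}$.
\end{lem}

\begin{proof}
Mollify $E$ in $x$. The corresponding flows preserve the Lebesgue measure. Hence the laws of their trajectories, started from the uniform distribution on $B_R$, satisfy the stated bound. These laws live on a common compact subset of $C^1$, and the mollified forces converge uniformly. Any weak limit point has the required properties.
\end{proof}

\section{Pairs of trajectories and restatement of the main result}\label{res}

Fix $R$. The curves of $\cT_1(z)$, $z\in B_R$, stay in a bounded set that is determined by $R$ and the sup norms of the $E_i$. We may therefore cut off the $E_i$ outside a large ball without changing these curves. After composing each $E_i$ with an invertible matrix, we may also suppose that the rows of $P_i$ are orthonormal. Both reductions are in force from now on.

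\begin{theo}\label{pairs}
Assume \eqref{force} and \eqref{range}, and let $L>0$ and $\eps\in(0,1]$. Let $X,Y$ be families of curves on a measure space $(\Omega,\mu)$ with $\mu(\Omega)\le1$. Suppose that
$$\ddot X=E(t,X),\qquad Y\in\cT_\eps(X(0),\dot X(0)),\qquad\|X\|,\|Y\|\le L,$$
and that, for all $t\in[0,1]$ and all Borel sets $A$,
\begin{equation}\label{compress}
\mu\{(X(t),\dot X(t))\in A\}\le L|A|.
\end{equation}
Then, for all $\Lambda\ge2$,
$$\mu\{\|Y-X\|\ge\Lambda\eps\}\le C(\log\Lambda)^{\frac12-\alpha}.$$
\end{theo}

No condition of the type \eqref{compress} is imposed on $Y$. Let us introduce
$$D(t):=|Y(t)-X(t)|+|\dot Y(t)-\dot X(t)|\quad\hbox{and}\quad\Omega_{J,\delta}:=\{D\le\delta\hbox{ on }J\}.$$
Our aim is to show that, for all intervals $J\subset[0,1]$ and all $\delta\ge\eps$,
\begin{equation}\label{key}
\Bigl\|\int_J(\ddot Y-\ddot X)\dd t\Bigr\|_{L^2(\Omega_{J,\delta})}\le C\delta|J|^\alpha.
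\end{equation}
When $n=d-1$, a small set of slow trajectories will have to be removed first. The H\"older bound only gives $C\delta^\alpha|J|$ for $\delta\le1$. In \eqref{key}, the two exponents are exchanged, which restores a linear dependence on the separation. The exchange is made possible by the following lemma, where $(G,P)$ stands for any of the pairs $(E_i,P_i)$.

\begin{lem}\label{aver}
Let $\psi\in\cS_0$ and $K,\Gamma>0$, and let the positive numbers $\ell,\varrho,\theta$ satisfy
\begin{equation}\label{scales}
\ell\le\varrho\le1\quad\hbox{and}\quad\ell\varrho^\alpha\le\theta^2\le1.
\end{equation}
Let $(\Omega',\mu')$ be a finite measure space. Consider a family $W$ of $C^{1,1}$ curves on an interval $J\subset[0,1]$, and a measurable family $a$ of scalar Lipschitz functions on $J$, such that
\begin{equation}\label{approx}
|a|+|\dot a|+|W|+|\dot W|\le K,\qquad|\ddot W-E(t,W)|\le K\theta^2/\ell.
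\end{equation}
Assume that, for all $t\in J$ and $x,v\in\R^m$,
\begin{multline}\label{spread}
\mu'\bigl\{|PW(t)-Px|\le\ell,\ |W(t)-x|\le2\varrho,\ |\dot W(t)-v|\le\theta\bigr\}\\
\le\Gamma\,\ell^d\varrho^{m-d}\theta^m.
\end{multline}
Then, with $C$ independent of $\Gamma$,
$$\Bigl\|\int_Ja(t)\,(\psi_\ell*G)(t,PW(t))\dd t\Bigr\|_{L^2(\Omega')}\le C\,\Gamma^{1/2}\ell^\alpha\bigl(\ell|J|+\theta|J|^2\bigr)^{1/2}.$$
\end{lem}

The argument is divided as follows.
\begin{enumerate}
\item We prove Lemma \ref{aver}, by attaching a wave packet to each curve.
\item We estimate the contribution to \eqref{key} of the wavelengths $\ell\ge\delta$. This is where $\alpha>3/5$ is first needed.
\item We treat the wavelengths $\ell<\delta$, at which $Y$ may concentrate. This gives \eqref{key} for $n=d$.
\item For time independent forces, we save one dimension by shifting the trajectories in time.
\item We count the times at which $D$ doubles, and obtain Theorem \ref{pairs}.
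\item We deduce Theorem \ref{main}.
\end{enumerate}

\section{Proof of the main result}\label{proof}

\subsection*{Step 1: Proof of Lemma \ref{aver}}
We argue with one component of $G$ at a time. By a finite partition of unity on the Fourier side, we may suppose that $\widehat\psi$ is supported in a half-space that stays away from the origin. After rotating the coordinates, we can thus write $x=(y,y')$ with $y=Px$, and assume that
$$\operatorname{supp}\widehat\psi\subset\{\xi_1\le-c\}\quad\hbox{for some }c>0.$$
Accordingly, $W=(PW,W')$. The primed variables are absent if $m=d$.

In any dimension, let $\phi$ denote a smooth function of integral $1$ supported in the unit ball. Given $h\in L^2(\Omega')$ of norm $1$, we define
\begin{align*}
k(t,\omega,x,v)&:=\psi_\ell(PW-y)\,\phi_\varrho(W'-y')\,\phi_\theta(v-\dot W),\\
F(t,x,v)&:=\int_{\Omega'}h\,a\,k\dd\mu',\\
S&:=\partial_tF+v\cdot\nabla_xF+E(t,x)\cdot\nabla_vF.
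\end{align*}

\smallbreak
We first bound $F$ and $S$. A direct computation gives
$$(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)k=(v-\dot W)\cdot\nabla_xk+\bigl(E(t,x)-\ddot W\bigr)\cdot\nabla_vk.$$
On the support of $k$ we have $|v-\dot W|\le\theta$ and, by \eqref{scales} and \eqref{approx},
$$|E(t,x)-\ddot W|\le C\bigl(\varrho+|y-PW|\bigr)^\alpha+K\frac{\theta^2}\ell\le C\frac{\theta^2}\ell\Bigl(1+\frac{|y-PW|}\ell\Bigr).$$
Note that \eqref{scales} implies $\theta\ge\ell$. As $\psi$ is a Schwartz function, it follows that
$$|ak|\le C\Phi\quad\hbox{and}\quad|(\partial_t+v\cdot\nabla_x+E\cdot\nabla_v)(ak)|\le C\frac\theta\ell\,\Phi,$$
where
$$\Phi:=\frac1{\ell^d\varrho^{m-d}\theta^m}\Bigl(1+\frac{|y-PW|}\ell\Bigr)^{-d-1}\one_{\{|y'-W'|\le\varrho,\ |v-\dot W|\le\theta\}}.$$
For fixed $\omega$, we have $\iint\Phi\dd x\dd v\le C$. For fixed $(x,v)$, covering $\R^d$ by a lattice of balls of radius $\ell$ and using \eqref{spread}, we get $\int\Phi\dd\mu'\le C\Gamma$. Schur's test then yields
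\begin{equation}\label{FS}
\|F(t)\|_{L^2}\le C\Gamma^{1/2}\quad\hbox{and}\quad\|S(t)\|_{L^2}\le C\Gamma^{1/2}\frac\theta\ell.
\end{equation}
The same argument shows that $F$ is Lipschitz in time with values in $L^2$, and that $F(t)\in H^1$. In addition, $F$ is supported in a fixed bounded set with respect to $(y',v)$. These facts justify the computation below.

\smallbreak
Let $(\xi,\zeta)$ be the Fourier variables dual to $(x,v)$, and let $\Pi$ be the orthogonal projection with symbol $\one_{\{\zeta_1>0\}}$. It commutes with the skew-symmetric operator $E(t,x)\cdot\nabla_v$. Hence the force does not contribute to the derivative of $\|\Pi F\|_{L^2}^2$. Since $v\cdot\nabla_x$ becomes $-\xi\cdot\nabla_\zeta$ on the Fourier side, we find that
\begin{align*}
\frac{\mathrm d}{\mathrm dt}\|\Pi F\|_{L^2}^2
&=2\operatorname{Re}\langle\Pi F,S\rangle+\int_{\{\zeta_1>0\}}\xi\cdot\nabla_\zeta|\widehat F|^2\\
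&=2\operatorname{Re}\langle\Pi F,S\rangle-\int_{\{\zeta_1=0\}}\xi_1|\widehat F|^2.
\end{align*}
By construction, $\xi_1\ge c/\ell$ on the support of $\widehat F$. Up to a constant factor, the trace of $\widehat F$ on $\{\zeta_1=0\}$ is the Fourier transform of $\int F\dd v_1$. Integrating over $J$ and using \eqref{FS}, we obtain
$$\int_J\Bigl\|\int F\dd v_1\Bigr\|_{L^2}^2\dd t\le C\Gamma\bigl(\ell+\theta|J|\bigr).$$
The Cauchy--Schwarz inequality in the bounded variables $y',v_2,\dots,v_m$ now shows that the function
$$\rho(t,y):=\iint F\dd y'\dd v=\int_{\Omega'}h\,a\,\psi_\ell(PW-y)\dd\mu'$$
satisfies
\begin{equation}\label{rho}
\int_J\|\rho(t)\|_{L^2}^2\dd t\le C\Gamma\bigl(\ell+\theta|J|\bigr).
\end{equation}

\smallbreak
Finally, $\widehat\rho(t)$ vanishes for $|\xi|<c/\ell$. By Lemma \ref{basic}(c),
\begin{align*}
\Bigl|\int_{\Omega'}h\int_Ja\,(\psi_\ell*G)(t,PW)\dd t\dd\mu'\Bigr|
&=\Bigl|\int_J\int_{\R^d}G\rho\dd y\dd t\Bigr|\\
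&\le C\ell^\alpha\int_J\|\rho(t)\|_{L^2}\dd t.
\end{align*}
We conclude by \eqref{rho}, taking the supremum over $h$.\qed

\subsection*{Step 2: Wavelengths larger than the separation}
We start the proof of \eqref{key}. Since the accelerations are bounded, we may assume that $\eps\le\delta\le1$. Let us expand each $E_i$ as in Lemma \ref{basic}(b). On $\Omega_{J,\delta}$, the error $\ddot Y-E(t,Y)$ and the Lipschitz terms $\chi_2*E_i$ contribute at most $C\delta|J|$. It remains to bound $\sum_\ell I_\ell$ for each pair $(G,P)=(E_i,P_i)$, where $G^\ell:=\varphi_\ell*G$ and
$$I_\ell:=\Bigl\|\int_J\bigl(G^\ell(t,PY)-G^\ell(t,PX)\bigr)\dd t\Bigr\|_{L^2(\Omega_{J,\delta})}.$$

Let $\ell\ge\delta$. Setting $W_\lambda:=X+\lambda(Y-X)$ and $(a_1,\dots,a_d):=P(Y-X)/\delta$, we write
$$G^\ell(t,PY)-G^\ell(t,PX)=\frac\delta\ell\sum_{j=1}^d\int_0^1a_j\,\bigl((\partial_j\varphi)_\ell*G\bigr)(t,PW_\lambda)\dd\lambda.$$
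We apply Lemma \ref{aver} on $\Omega_{J,\delta}$, with $\varrho=\ell$ and $\theta=\ell^{(1+\alpha)/2}$. Condition \eqref{approx} holds because $|a_j|+|\dot a_j|\le1$ and
$$|\ddot W_\lambda-E(t,W_\lambda)|\le C\delta^\alpha+\eps\le C\ell^\alpha=C\theta^2/\ell.$$
The point $(W_\lambda,\dot W_\lambda)$ is within $\delta$ of $(X,\dot X)$, and $\delta\le\ell\le\theta$. Hence \eqref{compress} gives \eqref{spread} with $\Gamma=C$. Combining the lemma with the pointwise bound of Lemma \ref{basic}(a), we get
$$I_\ell\le C\delta\,\ell^{\alpha-1}\min\bigl\{|J|,(\ell|J|)^{1/2}\bigr\}+C\delta\,\ell^{(5\alpha-3)/4}|J|.$$
We sum the first term separately over $\ell\ge|J|$ and $\ell<|J|$, using $1/2<\alpha<1$. The second one is summable because $\alpha>3/5$. Therefore
\begin{equation}\label{low}
\sum_{\ell\ge\delta}I_\ell\le C\delta|J|^\alpha.
\end{equation}

\subsection*{Step 3: Wavelengths smaller than the separation}
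Let now $r:=\ell/\delta<1$. We no longer use the difference structure, and apply Lemma \ref{aver} on $\Omega_{J,\delta}$ to $W=X$ and $W=Y$ separately, with
\begin{equation}\label{choice}
a=1,\qquad\varrho=\delta,\qquad\theta=\max\bigl\{\delta,(\ell\delta^\alpha)^{1/2}\bigr\}.
\end{equation}
Then \eqref{scales} is fulfilled, and so is \eqref{approx} since $\eps\le\delta\le\theta^2/\ell$. The event in \eqref{spread} forces $|X(t)-x|\le3\delta$ and $|\dot X(t)-v|\le2\theta$. By \eqref{compress}, its measure is at most $C\delta^m\theta^m$, so we may take $\Gamma=Cr^{-d}$. Together with Lemma \ref{basic}(a), this gives, for $n=d$,
\begin{equation}\label{high}
I_\ell\le C\ell^\alpha|J|\sum_{j=1}^3\min\{1,A_j\},
\end{equation}
where
$$A_1:=r^{-\frac n2}\Bigl(\frac\ell{|J|}\Bigr)^{\frac12},\qquad A_2:=r^{-\frac n2}\delta^{\frac12},\qquad A_3:=r^{-\frac n2}(\ell\delta^\alpha)^{\frac14}.$$
Recall that $\min\{1,A\}\le A^\lambda$ for $0\le\lambda\le1$. We take $\lambda=2(1-\alpha)$ for $A_1$ and $A_2$, and $\lambda=4(1-\alpha)/(1+\alpha)$ for $A_3$. Both choices are allowed since $\alpha>3/5$. They lead to
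\begin{align*}
\ell^\alpha|J|\min\{1,A_1\}&\le\delta|J|^\alpha\,r^{1-n(1-\alpha)},\\
\ell^\alpha|J|\min\{1,A_2\}&\le\delta|J|\,r^{\alpha-n(1-\alpha)},\\
\ell^\alpha|J|\min\{1,A_3\}&\le\delta|J|\,r^{\alpha-(2n-1)\frac{1-\alpha}{1+\alpha}}.
\end{align*}
By \eqref{range}, we have $n(1-\alpha)<\alpha$. Thus the first two exponents of $r$ are positive. So is the third one, because
$$(2n-1)(1-\alpha)<3\alpha-1\le\alpha(1+\alpha).$$
Summing over $\ell$, we arrive at
\begin{equation}\label{highsum}
\sum_{\ell<\delta}\ell^\alpha|J|\sum_{j=1}^3\min\{1,A_j\}\le C\delta|J|^\alpha.
\end{equation}
This inequality only uses \eqref{range}, and is valid for both values of $n$. For $n=d$, it follows from \eqref{low}, \eqref{high} and \eqref{highsum} that \eqref{key} holds.

\subsection*{Step 4: The case of a time independent force}
In this step, $d\ge2$, the $E_i$ do not depend on $t$, and $n=d-1$. For $\kappa\in(0,1]$, let
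$$\Omega^\kappa:=\bigl\{|P_i\dot X(t)|\ge\kappa\ \hbox{ for all }i\hbox{ and all }t\in[0,1]\bigr\}.$$
Outside this set, we have $|P_i\dot X(j\kappa)|\le C\kappa$ for some $i$ and some integer $j\in[0,1/\kappa]$. Hence \eqref{compress} and the bound $\|X\|\le L$ imply that
\begin{equation}\label{slow}
\mu(\Omega\setminus\Omega^\kappa)\le C\kappa^{d-1}\le C\kappa.
\end{equation}
We claim that, for all $J$ and all $\delta\ge\eps$,
\begin{equation}\label{key2}
\Bigl\|\int_J(\ddot Y-\ddot X)\dd t\Bigr\|_{L^2(\Omega_{J,\delta}\cap\Omega^\kappa)}\le C\kappa^{-1/2}\delta|J|^\alpha.
\end{equation}
Again we may take $\delta\le1$. Let $c_0>0$ be a small constant. If $|J|\le2\delta$ or $\delta\ge c_0\kappa$, the claim follows from the pointwise bound $|\ddot Y-\ddot X|\le C\delta^\alpha$. We thus suppose that $|J|>2\delta$ and $\delta<c_0\kappa$. In view of \eqref{low}, only the wavelengths $\ell<\delta$ need attention.

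Let $Z$ be either $X$ or $Y$, and write $J=[t_1,t_2]$ and $J'=[t_1,t_2-\delta]$. On the space
$$\Omega':=(\Omega_{J,\delta}\cap\Omega^\kappa)\times[0,\delta],\qquad\mu':=\mu\otimes\frac{\mathrm ds}\delta,$$
we consider the curves $W(t):=Z(t+s)$, $t\in J'$. We keep the parameters \eqref{choice}. As the force is autonomous, \eqref{approx} still holds. Furthermore, by Lemma \ref{basic}(a),
\begin{equation}\label{shift}
\Bigl|\int_JG^\ell(PZ)\dd t-\int_{J'}G^\ell(PW)\dd t\Bigr|\le C\delta\ell^\alpha.
\end{equation}

Let us check \eqref{spread}. If $(\omega,s)$ belongs to the event there, then $|X(t)-x|\le C\delta$ and $|\dot X(t)-v|\le C\theta$. This confines $\omega$ to a set of measure at most $C\delta^m\theta^m$. Fix such an $\omega$, and let $e$ be the unit vector in the direction of $P\dot X(t)$. If $c_0$ is small enough, then
$$e\cdot P\dot Z(t+s)\ge\kappa-C\delta\ge\kappa/2\quad\hbox{for all }s\in[0,\delta].$$
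Consequently, the condition $|PZ(t+s)-Px|\le\ell$ confines $s$ to a set of length at most $4\ell/\kappa$. We may therefore take
$$\Gamma=C\kappa^{-1}r^{-(d-1)}.$$

Lemma \ref{aver} now yields \eqref{high} on $\Omega_{J,\delta}\cap\Omega^\kappa$, with $n=d-1$, with an extra factor $\kappa^{-1/2}$, and with the additional error \eqref{shift}. These errors sum to at most $C\delta^{1+\alpha}\le C\delta|J|^\alpha$. Hence \eqref{key2} follows from \eqref{highsum}.

\subsection*{Step 5: Counting the doubling times}
To treat both cases at once, we put $\kappa=1$ and $\Omega^\kappa=\Omega$ when $n=d$, so that \eqref{key2} always holds. What follows is a discrete version of the logarithmic estimate of Crippa and De Lellis \cite{CDL}.

Let $q\ge2$ be an integer and $Q:=2^{q+1}$. For $0\le k\le Q$, we set $\delta_k:=2^k\eps$ and
$$H_k:=\frac1{\delta_k}\sum_{j\ge q}\ \max_{|J|=2^{-j}}\one_{\Omega_{J,\delta_k}}\Bigl|\int_J(\ddot Y-\ddot X)\dd t\Bigr|.$$
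The maximum is taken over the $2^j$ closed dyadic subintervals of $[0,1]$ of length $2^{-j}$. Bounding it by the square root of the sum of squares and using \eqref{key2}, we obtain
\begin{equation}\label{Hk}
\|H_k\|_{L^2(\Omega^\kappa)}\le C\kappa^{-1/2}\sum_{j\ge q}2^{j(\frac12-\alpha)}\le C\kappa^{-1/2}Q^{\frac12-\alpha}.
\end{equation}

Consider a pair of curves with $\|Y-X\|\ge2^Q\eps$. Since $D(0)\le\eps$, there is a first time $\sigma_k$ at which $D=\delta_k$, and $0\le\sigma_0<\dots<\sigma_Q\le1$. At least $Q/2$ of the intervals $[\sigma_{k-1},\sigma_k]$ have length at most $2/Q=2^{-q}$. On such an interval, $D\le\delta_k$. Up to a null set, the interval is the union of its maximal dyadic subintervals, of which there are at most two of each length. Therefore
$$\frac{\delta_k}2=D(\sigma_k)-D(\sigma_{k-1})\le2^{-q}\delta_k+2\delta_kH_k,$$
which gives $H_k\ge1/8$. We deduce that $\sum_{k=1}^QH_k^2\ge Q/128$ for this pair. By Chebyshev's inequality and \eqref{Hk},
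$$\mu\bigl(\Omega^\kappa\cap\{\|Y-X\|\ge2^Q\eps\}\bigr)\le C\kappa^{-1}Q^{1-2\alpha}.$$
If $n=d-1$, we choose $\kappa=Q^{\frac12-\alpha}$ and add \eqref{slow}. In both cases, we end up with
$$\mu\{\|Y-X\|\ge2^Q\eps\}\le CQ^{\frac12-\alpha}.$$
For $\Lambda\ge2^8$, take the largest admissible $Q$ with $2^Q\le\Lambda$. For smaller $\Lambda$, it is enough to enlarge the constant. This proves Theorem \ref{pairs}.\qed

\subsection*{Step 6: Stability and uniqueness}
Let $\Lambda\ge4$, and let $A$ be the set in \eqref{stab}. It is compact. For every solution $X$ with initial datum $z\in A$, the triangle inequality provides some $Y\in\cT_\eps(z)$ with $\|Y-X\|\ge\Lambda\eps/2$. The pairs $(X,Y)$ with these properties form a compact set. As a continuous surjection between compact metric spaces has a Borel right inverse, we can select $Y$ as a Borel function of $X$.

We apply Theorem \ref{pairs} to these pairs, with the measure of Lemma \ref{incomp} restricted to the solutions that start in $A$. This gives
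$$\frac{|A|}{|B_R|}\le C\Bigl(\log\frac\Lambda2\Bigr)^{\frac12-\alpha},$$
whence \eqref{stab}. The range $2\le\Lambda<4$ is trivial.

Finally, solutions exist for all $z$ by Carath\'eodory's theorem. Let $\eta>0$. Since $\cT_0(z)\subset\cT_\eps(z)$, Inequality \eqref{stab} with $\Lambda=\eta/\eps$ shows that, for small $\eps$,
$$\bigl|\{z\in B_R:\ \diam\cT_0(z)\ge\eta\}\bigr|\le C\Bigl(\log\frac\eta\eps\Bigr)^{\frac12-\alpha}.$$
The right-hand side tends to $0$ with $\eps$. As $\eta$ and $R$ are arbitrary, $\cT_0(z)$ is a singleton for almost every $z$. The proof of Theorem \ref{main} is complete.\qed

\appendix
\section{Proofs of Corollary \ref{cor} and Proposition \ref{counter}}

\begin{proof}[Proof of Corollary \ref{cor}]
We use the superposition principle \cite[Theorem 3.4]{AC}. It states that if a narrowly continuous curve $(f_t)$ of probability measures solves the continuity equation with a Borel field $b$, and $\iint|b|(1+|z|)^{-1}\dd f_t\dd t<\infty$, then the $f_t$ are the time marginals of a probability measure concentrated on the integral curves of $b$.

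Here $b=(v,E)$ has linear growth, so the principle applies. By Theorem \ref{main}, the integral curve starting from $z$ is unique for $f_0$-almost every $z$. Hence $f_t$ is the image of $f_0$ under the flow. Conversely, the flow is continuous on the Borel set of data for which uniqueness holds, by compactness. The image of $f_0$ is thus well defined, and it solves \eqref{vlasov} by the chain rule.
\end{proof}

\begin{proof}[Proof of Proposition \ref{counter}]
As in \cite{Kum}, we let a very thin Cantor set of trajectories spread, backward in time, over a whole ball.

\smallbreak
\emph{Steering finitely many curves.} Let $\beta$ be a smooth function, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$. For $w\in\R^d$, $r\in(0,1]$ and $M\ge1$, set
$$U_w(x):=(w\cdot x)\,\beta\bigl(M^{-1}\log(|x|/r)\bigr).$$
This function is supported in $\{|x|\le r\}$, and we have $\nabla U_w(0)=w$ and $|\nabla U_w|\le C|w|$. Its Hessian is bounded by $C|w|/(M|x|)$ and vanishes for $|x|<re^{-M}$. Hence $\|\nabla^2U_w\|_{L^d}\le C|w|M^{1/d-1}$.

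Consider finitely many smooth curves $\gamma_j$ on a compact time interval. Suppose that no two of them occupy the same position at the same time, and that $|\ddot\gamma_j|\le A$. Put
$$V(t,x):=-\sum_jU_{\ddot\gamma_j(t)}\bigl(x-\gamma_j(t)\bigr).$$
For small $r$, the terms have disjoint supports, and every $\gamma_j$ solves Newton's equation with $E=-\nabla V$. For large $M$, since $d\ge2$,
\begin{equation}\label{steer}
\|E(t)\|_{L^\infty}+\|\nabla E(t)\|_{L^d}\le CA,
\end{equation}
where $C$ does not depend on the number of curves.

\smallbreak
\emph{Construction of the force.} We call $(X(t)-t\dot X(t),\dot X(t))$ the \emph{label} of a curve $X$ at time $t$. It is constant for a uniform motion. Let $t_k:=2^{-k}$ and $\eps_k:=8^{-k}\eps_0$. By induction, we define the force on $[t_k,1]$ and a finite family $\cB_k$ of disjoint closed balls of labels, with radii at most $\eps_k$. The center of a ball $B$ is denoted by $c_B$. We choose $\cB_0$ so that every point of $B_R$ is at distance less than $\eps_0$ from some center.

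Suppose that $\cB_k$ is given. For each $B\in\cB_k$, take a finite $\eps_{k+1}/2$-dense subset of the ball of center $c_B$ and radius $\eps_k$, and list each of its points twice. For each entry $p$ of the list, interpolate with a smooth step function of time between the uniform motion with label $p$, near $t_{k+1}$, and the uniform motion with label $c_B$, near $t_k$. The acceleration of the resulting curve vanishes near both endpoints, and is bounded by $C4^k\eps_k$.

Next, translate each curve by a constant vector, smaller than $\eps_{k+1}/2$ and than the radius of $B$. The difference of two smooth curves has a null image in $\R^d$. So, for almost every choice of these vectors, no two of the translated curves ever meet. We define the force on $[t_{k+1},t_k]$ by steering them as above.

The labels of these curves are distinct at time $t_{k+1}$, and lie in the interior of the corresponding balls $B$ at time $t_k$. Around the former we choose disjoint closed balls of radii at most $\eps_{k+1}$, so small that the flow from $t_{k+1}$ to $t_k$ maps each of them into its ball $B$. We call them the children of $B$, and they form $\cB_{k+1}$. By construction,
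\begin{equation}\label{children}
|z-c_B|<\eps_k\ \Longrightarrow\ |z-c_{B'}|<\eps_{k+1}\ \hbox{ for at least two children $B'$ of $B$}.
\end{equation}
On $[t_{k+1},t_k]$, the right-hand side of \eqref{steer} is at most $C2^{-k}\eps_0$. Setting $V(0,\cdot)=0$ and taking $\eps_0$ small, we obtain a force with the announced regularity and bound. Its support is compact, since all the curves stay in a bounded set.

\smallbreak
\emph{Non-uniqueness.} Let $z\in B_R$. By \eqref{children}, there are uncountably many sequences $B^k\in\cB_k$ such that $B^{k+1}$ is a child of $B^k$ and $|z-c_{B^k}|<\eps_k$ for all $k$. For each of them, the images of the balls $B^k$ under the flow from $t_k$ to $1$ are nested nonempty compact sets. A point of their intersection gives a solution on $(0,1]$ whose label at time $t_k$ lies in $B^k$, for every $k$. As $E$ is bounded, this solution extends to $t=0$, with initial datum $z$. Different sequences give different solutions, because the balls of each generation are disjoint.
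\end{proof}

\end{document}
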